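\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\Sbar}{\overline{S}}
\newcommand{\eps}{\varepsilon}

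\begin{document}

\title{Integral points on odd degree hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the curves $y^2=f(x)$, where $f\in\Z[X]$ is monic of a fixed odd
degree $2g+1\ge 3$.  We prove that, in every genus, $100\%$ of these curves
have no integral point, and that the average number of integral points is
zero.  More generally, outside a proportion $O(H^{-\delta})$ of the curves of
height at most $H$, every affine rational point has a denominator whose
radical exceeds $H^{\delta}$.
\end{abstract}


\maketitle


\section{Introduction}
\label{intro}

Siegel \cite{Siegel} showed that the curve $C_f\colon y^2=f(x)$ has finitely
many integral points whenever $f\in\Z[X]$ is separable of degree at least
three.  One expects that a typical such curve has none.  The difficulty is
that the known height bounds leave room for points exponentially larger than
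the coefficients of $f$.  Diophantine approximation shows that one curve cannot
have many of these, but it does not prevent every curve from having one.  In
this paper we exclude that possibility by comparing points on different curves.

Fix $g\ge 1$, and put $n:=2g+1$ and $D:=n(n+1)/2$.  Let $\F(H)$ be the set of
separable polynomials
\[
f=X^n+c_1X^{n-1}+\dots+c_n\in\Z[X]\quad\text{with $|c_i|\le H^i$ for all $i$},
\]
so that $\#\F(H)\sim 2^nH^D$.  For an affine rational point $P=(x,y)$ of $C_f$,
let $\rad(P)$ be the product of the primes dividing the denominator of $x$.

\begin{thm}
\label{mainthm}
For every $g\ge 1$ there exists $\delta>0$ such that the number of pairs
$(f,P)$, with $f\in\F(H)$ and $P$ an affine rational point of $C_f$ satisfying
$\rad(P)\le H^{\delta}$, is $O_g(H^{D-\delta})$.
\end{thm}

The theorem is unconditional, and it places no restriction on the height
of~$P$.  It has the following immediate consequence.

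\begin{cor}
\label{maincor}
Fix $g\ge 1$ and a finite set of primes $S$.  The average number of
$S$-integral points on $C_f$, for $f\in\F(H)$, is $O(H^{-\delta})$.  In
particular $100\%$ of the curves $C_f$ have no $S$-integral point, and $100\%$
of the monic integer polynomials of degree $2g+1$ take no square value on\/
$\Z$.
\end{cor}

Both statements remain true in the subfamily $c_1=0$, with $D-1$ in place
of~$D$.  Indeed, the translations $X\mapsto X+k$ with $0\le k\le H$ turn each
pair in that subfamily into at least $H$ pairs with $f\in\F(O(H))$, and no pair
arises twice.  Thus the case $g=1$ covers the elliptic curves $y^2=x^3+Ax+B$
ordered by naive height.  Local obstructions do not account for
Corollary~\ref{maincor}.  By the Weil bound $C_f$ has a $\Z_p$-point for all
$p>p_0(g)$, so a positive proportion of the curves have integral points
everywhere locally.

For elliptic curves, Alp\"oge \cite{Alpoge} and Kim \cite{Kim} proved that the
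average number of integral points is bounded.  Alp\"oge and Ho \cite{AH}
bounded the second moment, and recorded the expectation that the average is
zero.  For $g\ge 2$, Bhargava and Gross \cite{BG} and Poonen and Stoll
\cite{PS} predict that $100\%$ of the curves $C_f$ have no affine rational
point.  Poonen and Stoll proved that a positive proportion have none when
$g\ge 3$, and that the proportion tends to $1$ as $g\to\infty$.  Their lower
bound is smaller than $1$ for each fixed $g$.  Laga and Thorne \cite{LT}
obtained a density-one statement in each genus, for points of small height.
Corollary~\ref{maincor} settles the $S$-integral form of the prediction in
every genus.  We do not prove the prediction for arbitrary rational points;
see Section~\ref{sec questions}.

The proof has two parts.  The first is a $2$-descent.  Following Bhargava and
Gross, we attach to a point $P$ a unimodular lattice with a self-adjoint
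operator, and we reduce this lattice with respect to the norm used by Laga and
Thorne.  Apart from a negligible number of cases, $P$ then gives an integral
vector on a member of one of two explicit families.  Each family has about as
many members as $\F(H)$, and the coordinates of the vector in a suitable
eigenbasis are proportional to the numbers $\sqrt{x-\theta}$ with
$f(\theta)=0$.  When $x$ is large these numbers are nearly equal up to sign, so
the vector is an unusually good approximation to an algebraic direction.  This
is also the starting point of the proof of Siegel's theorem by Corvaja and
Zannier \cite{CZ}.

The second part is a gap principle which runs across the family.  The
algebraic directions belonging to nearby members are defined over unrelated
number fields, but they are values of a single analytic function.  We
construct one linear form, with polynomial coefficients, which is small along
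this function.  The product formula forces the form to vanish at every nearby
solution of a given size.  For very large solutions it must even vanish to high
order along the deformation which keeps the eigencoordinates constant, and a
Wronskian shows that this can happen only boundedly often on a line.  For the
remaining solutions we obtain an algebraic relation of bounded degree, and
conclude by a quantitative form of Hilbert's irreducibility theorem.

The individual devices here are classical.  Auxiliary polynomials and
Wronskians go back to Thue and Siegel, and were applied to pencils by Amoroso,
Masser and Zannier \cite{AMZ}.  Playing radii of convergence against
Eisenstein denominators is a standard part of the theory of $G$-functions
\cite{Bombieri}, and our treatment of points of moderate height is close to the
method of Bombieri and Pila \cite{BP}.

Section~\ref{sec known} collects the known results that we need.  We introduce
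the two families in Section~\ref{sec families} and carry out the descent in
Section~\ref{sec reduction}.  The linear form is constructed in
Section~\ref{sec auxiliary} and applied in Sections~\ref{sec large}
and~\ref{sec moderate}.  Section~\ref{sec proof} completes the proof of
Theorem~\ref{mainthm}, and Section~\ref{sec questions} describes what remains
open.

\begin{notation}
The parameter $H$ is always large.  Implied constants, and the rate of decay of
$o(1)$ as $H\to\infty$, depend only on $g$ unless we indicate otherwise.  We
write $|t|$ for the maximum norm of a vector, $|I|$ for the degree of a
multi-index, and $u_+:=\max(u,0)$.  For a finite set of primes $S$ we put
\[
\Sbar:=S\cup\{\infty\},\qquad s:=\#\Sbar,\qquad r:=\prod_{p\in S}p .
\]
An \emph{$S$-number} is a positive integer all of whose prime factors lie in
$S$.  If $r\le H$, then $s\log s\ll\log H$, and by Rankin's trick there are only
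$H^{o(1)}$ $S$-numbers up to $H^{O(1)}$.  For every place $v$ of $\Q$ we fix an
embedding of $\Qbar$ in $\C_v$, where $\C_\infty=\C$.  We write
$E_f:=\Q[X]/(f)$ and let $\vartheta\in E_f$ be the class of $X$.  The letter
$\theta$ denotes a root of $f$, and $\xi(\theta)$ is the image of $\xi\in E_f$
under $\vartheta\mapsto\theta$.  The \emph{square class} of a point $(x,y)$
with $y\ne0$ is the class of $x-\vartheta$ in $E_f^*/E_f^{*2}$.
\end{notation}


\section{Known bounds for integral points}
\label{sec known}

We need an a priori bound for heights.  The following is the case $K=\Q$ of a
theorem of B\'erczes, Evertse and Gy\H{o}ry \cite[Thm.~2.2]{BEG}, which rests on
Baker's method.

\begin{thm}
\label{baker}
Let $f\in\Z[X]$ be separable of degree $n\ge3$, with coefficients of absolute
value at most $U$.  If $(x,y)$ is an $S$-integral point of $C_f$, then the
logarithmic height of $x$ is at most $(4ns)^{212n^4s}\,r^{20n^3}\,U^{50n^4}$.
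\end{thm}

When $r\le H$ and $U\le H^{O(1)}$, this bound is $H^{O(1)}$.  Next we recall
Evertse's bound for the unit equation \cite{Evertse}.

\begin{thm}
\label{evertse}
Let $K$ be a number field, and let $\Sigma$ be a finite set of places of $K$
containing the infinite ones.  There are at most
$3\cdot7^{[K:\Q]+2\#\Sigma}$ elements $\xi\in K$ such that $\xi$ and $1-\xi$
are both $\Sigma$-units.
\end{thm}

Below we use twice that the functions $\sqrt{X-\theta_j}$, for distinct
constants $\theta_j$, are linearly independent over the constants.

\begin{cor}
\label{perclass}
If $f\in\F(H)$ and $r\le H$, then at most $H^{o(1)}$ $S$-integral points of
$C_f$ have any given square class.
\end{cor}

\begin{proof}
This is Siegel's argument.  Pick one such point $(x_0,y_0)$ and three roots
$\theta_1,\theta_2,\theta_3$ of $f$.  Let $K$ be generated by the numbers
$\sqrt{x_0-\theta_j}$, and let $\Sigma$ consist of the places lying over
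$\Sbar$ or dividing the discriminant of $f$.  Then $[K:\Q]\ll1$ and
$\#\Sigma=o(\log H)$.  For any point $(x,y)$ in question, the numbers
$u_j:=\sqrt{x-\theta_j}$ are $\Sigma$-integers of $K$.  Since
$u_i^2-u_j^2=\theta_j-\theta_i$, their differences are $\Sigma$-units.  So
Theorem~\ref{evertse} leaves $H^{o(1)}$ values for $\xi:=(u_1-u_2)/(u_1-u_3)$.
Given $\xi$, the number $x$ is a root of
\[
\prod_{\pm}\Bigl(\pm(1-\xi)\sqrt{X-\theta_1}\pm\sqrt{X-\theta_2}
 \pm\xi\sqrt{X-\theta_3}\Bigr),
\]
which is a nonzero polynomial of degree at most $4$.
\end{proof}

The next statement is a special case of a theorem of Browning and Heath-Brown
\cite[Thm.~1]{BHB}; see also \cite[\S3]{CD}.

\begin{thm}
\label{bhb}
Let $F\in\Z[\tau,Y]$ be absolutely irreducible of degree $d$, with
$\deg_YF\ge2$.  For $U\ge N\ge2$ and $\nu>0$, the number of integer zeros of
$F$ with $|\tau|\le N$ and $|Y|\le U$ is $O_{d,\nu}(U^{\nu}N^{1/2})$.
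\end{thm}

We need a version in several variables which is still uniform in the
coefficients.

\begin{cor}
\label{hilbert}
Let $F\in\Z[t_1,\dots,t_m,Y]$ be irreducible over $\Q$ of degree $d$, with
$\deg_YF\ge2$, and let $U\ge N\ge2$ and $\nu>0$.  The number of $t\in\Z^m$ with
$|t|\le N$, such that $F(t,Y)=0$ for some integer $|Y|\le U$, is
$O_{d,m,\nu}(U^{\nu}N^{m-1/2})$.
\end{cor}

\begin{proof}
If $F$ is not absolutely irreducible, then each rational zero of $F$ lies on two
conjugate factors.  Hence $t$ is a zero of the resultant of $F$ and
$\partial F/\partial Y$ with respect to $Y$.  This is a nonzero polynomial of
bounded degree, so there are $O(N^{m-1})$ such $t$.

Now let $F$ be absolutely irreducible.  By Bertini's theorem
\cite[Thm.~6.3]{Jouanolou}, for general $t,\beta\in\C^m$ the polynomial
$F(t+\tau\beta,Y)$ is absolutely irreducible, with the same total degree and
$Y$-degree as $F$.  By Noether's irreducibility forms
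\cite[Ch.~V, Thm.~2A]{Schmidt}, there is a nonzero polynomial $Z(t,\beta)$ of
bounded degree such that this holds whenever $Z(t,\beta)\ne0$.  Pick a nonzero
$\beta\in\Z^m$ of bounded size for which $Z(\,\cdot\,,\beta)\ne0$.  There are
$O(N^{m-1})$ points $t$ in our box with $Z(t,\beta)=0$.  The others lie in
$O(N^{m-1})$ progressions $t+\Z\beta$, and Theorem~\ref{bhb} applies to each of
these.
\end{proof}

Finally we record that polynomials are rarely small.

\begin{lemma}
\label{sublevel}
Let $F\in\Z[z_1,\dots,z_m]$ be nonzero of degree at most $d$, and put
$c:=1/(md)$.  The following hold with constants depending only on $m$ and $d$.
\begin{itemize}
\item[(a)] Suppose $F$ is homogeneous for some positive integer weights
$\wt z_i$, and $1\le N\le H$.  Among the $z\in\Z^m$ with $|z_i|\le H^{\wt z_i}$,
the proportion satisfying $|F(z)|<H^{\wt F}/N$ is $O(N^{-c})$.
\item[(b)] If $q\ge1$ has $j$ distinct prime factors, then the proportion of
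$z\in(\Z/q\Z)^m$ with $F(z)=0$ is at most $O(1)^j(\cont(F)/q)^c$, where
$\cont(F)$ is the content of $F$.
\end{itemize}
\end{lemma}

\begin{proof}
Work over $\R$ or $\Q_p$, and let $0<\xi\le1$.  Suppose a polynomial in one
variable, of degree at most $d$, has a coefficient of absolute value at least
$1$.  By factoring it, we see that it is $\gg\xi^d$ on the unit disc, except
within distance $\xi$ of a root.  By induction on the number of variables, such
a polynomial in $m$ variables is $\gg\xi^{md}$ on the unit polydisc outside a
set of measure $O(\xi)$.  This holds for any product of probability measures
which give mass $O(\xi)$ to discs of radius $\xi$.  Part (a) follows after
dividing $z_i$ by $H^{\wt z_i}$.  For (b), apply this to $F/\cont(F)$ at each
prime and use the Chinese remainder theorem.
\end{proof}


\section{Two families of coverings}
\label{sec families}

Each of our families has parameters $z=(z_1,\dots,z_m)$ with weights adding up
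to $D$.  It comes with a monic polynomial $f_z\in\Z[z][X]$ of degree $n$, a
polynomial $\rho_z\in\Z[z][X]$, a vector $\gamma_z\in\Z[z][X]^n$, and integers
$\sigma_1,\dots,\sigma_n$.

\begin{defi}
\label{families}
A \emph{family} is one of the following.
\begin{itemize}
\item[(I)] Fix a symmetric matrix $A\in\GL_n(\Z)$.  The parameters are the $D$
independent entries of a symmetric matrix $B$, each of weight $1$, with
$z_m=B_{nn}$.  Put $T:=A^{-1}B$ and $f_z:=\det(X-T)$.  Let $\gamma_z$ be the
last column of $\adj(X-T)A^{-1}$, let $\rho_z$ be the last entry of $\gamma_z$,
and let $\sigma_i:=g$.  The \emph{size} of this family is $\max|A_{ij}|$.
\item[(II)] The parameters are $c_1,\dots,c_n$, with $\wt c_i=i$, and
$f_z:=X^n+c_1X^{n-1}+\dots+c_n$.  Let $\gamma_z$ be the vector of coefficients
of $1,Y,\dots,Y^{n-1}$ in $(f_z(Y)-f_z(X))/(Y-X)$, let $\rho_z:=1$, and let
$\sigma_i:=i-1$.  The size of this family is $1$.
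\end{itemize}
\end{defi}

In both cases $\rho_z$ is independent of $z_m$, and
\begin{equation}
\label{basic}
\frac{\partial f_z}{\partial z_m}=\pm\rho_z,\qquad
\sigma_1+\dots+\sigma_n=gn .
\end{equation}
Let $\B(H)$ be the set of $z\in\Z^m$ with $|z_i|\le H^{\wt z_i}$ for all $i$.
With $\theta$ running through the roots of $f_z$, put
\[
\Delta(z):=\prod_\theta f_z'(\theta)\rho_z(\theta)\in\Z[z],\qquad
\Gamma_\theta:=\frac{\gamma_z(\theta)}{f_z'(\theta)\sqrt{\rho_z(\theta)}} .
\]
The vector $\Gamma_\theta$ is defined, up to sign, when $\Delta(z)\ne0$.  If $X$
is given weight $1$, then $f_z$, $\rho_z$, $\Delta$ and the entries of
$\gamma_z$ are homogeneous, and the $i$th entry of $\Gamma_\theta$ has weight
$-\sigma_i$.

\begin{lemma}
\label{eigen}
In every family, the polynomial $\Delta$ is nonzero, the map $z\mapsto f_z$ is
dominant, and the vectors $\Gamma_\theta$ form a basis of\/ $\C^n$ whenever
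$\Delta(z)\ne0$.  In case\/ {\rm(I)} we have
$T\Gamma_\theta=\theta\Gamma_\theta$ and
$\Gamma_\theta^{\mathsf t}A\Gamma_\theta=1/f_z'(\theta)$.
\end{lemma}

\begin{proof}
In case (II) the $\Gamma_\theta$ are, up to sign, the Lagrange interpolation
polynomials at the roots of $f_z$, and everything is clear.

In case (I), $T$ is self-adjoint for $A$.  So if $f_z$ is separable, then $T$
has an $A$-orthonormal eigenbasis $(v_\theta)$ over $\C$, and
$\adj(\theta-T)A^{-1}=f_z'(\theta)v_\theta v_\theta^{\mathsf t}$.  Thus
$\rho_z(\theta)\ne0$ exactly when the last entry of $v_\theta$ is nonzero, and
then $\Gamma_\theta=\pm v_\theta/\sqrt{f_z'(\theta)}$.  Conversely, every
orthonormal basis and every list of distinct eigenvalues arise from some
$z\in\C^m$.  The connected group $\SO(A)(\C)$ acts irreducibly on $\C^n$, so
all vectors of a general orthonormal basis have nonzero last entry.  The
assertions follow.
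\end{proof}

\begin{lemma}
\label{nosection}
In every family, the equation $y^2=f_z(x)$ has no solution with
$x,y\in\C(z_1,\dots,z_m)$.
\end{lemma}

\begin{proof}
In case (II), the coordinate ring of the affine curve over $\C(c_1,\dots,c_n)$
is a localization of $\C(c_1,\dots,c_{n-1})[X,Y]$, as we see by solving for
$c_n$.  So it is a unique factorization domain.  The ideal of a rational point
would then be generated by a function with a single simple zero and no pole
other than the point at infinity.  This is impossible since $g\ge1$.

In case (I), the proof of Lemma~\ref{eigen} shows that the fibre of
$z\mapsto f_z$ over a separable $f$ is a single orbit of $\SO(A)(\C)$.  This
group is a rational variety, so every rational map from it to $C_f$ is constant.
Hence $x$ and $y$ are constant on the general fibre.  They therefore lie in
$\C(c_1,\dots,c_n)$, which contradicts case (II).
\end{proof}

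Since $f$ is monic of odd degree, the denominator of the $x$-coordinate of a
rational point on $C_f$ is a square.  We always write $x=a/b^2$ in lowest
terms, with $b\ge1$.

\begin{defi}
\label{solution}
Fix a family, a nonzero integer $\kappa$ and a finite set of primes $S$.
A \emph{solution} is a pair $(z,x)$, with $z\in\Z^m$ and $x=a/b^2$, such that
$\Delta(z)\ne0$, the number $f_z(x)$ is a square in $\Q$, the set of primes
dividing $b$ is $S$, and
\[
w:=\sum_\theta u_\theta\Gamma_\theta\in\Z^n
\]
for some numbers $u_\theta$ satisfying $u_\theta^2=\kappa(a-b^2\theta)$.  We fix
one such $w$ for each solution.  We call $z\in\Z^m$ \emph{exceptional} if
$\Delta(z)=0$ or if there is a solution $(z,x)$.
\end{defi}

Most of our work goes into the following estimate, whose proof is completed in
Section~\ref{sec proof}.

\begin{prop}
\label{mainprop}
There exists $\eta_1\in(0,1)$, depending only on $g$, with the following
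property.  If $|\kappa|$, $r$ and the size of the family are at most
$H^{\eta_1}$, then $\B(H)$ has $O(H^{D-\eta_1})$ exceptional elements.
\end{prop}


\section{Descent and reduction}
\label{sec reduction}

In this section we show that almost all square classes of rational points are
accounted for by families of small size.  The lattice below is that of
Bhargava and Gross \cite{BG}.  The count is a version of their estimate for the
cusp, arranged so that it also covers the trivial square class.

\begin{prop}
\label{reduction}
Fix $\eta\in(0,1/2)$.  There is a set of at most $H^{D-\eta+o(1)}$ pairs,
each consisting of some $f\in\F(H)$ and a class in $E_f^*/E_f^{*2}$, with the
following property.  Let $f\in\F(H)$, let $(a/b^2,y)$ be a rational point of
$C_f$ with $y\ne0$, and let $S$ be the set of primes dividing $b$.  Unless $f$
and the square class of the point form a pair in this set, we have $f=f_z$ for
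a parameter $z$ such that one of the following holds.
\begin{itemize}
\item[(a)] $z\in\B(O(H^{1+2\eta}))$ is exceptional for $S$, for $\kappa=1$, and
for a family\/ {\rm(I)} of size $O(H^{2\eta})$.  The square class is determined
by $A$ and $z$.
\item[(b)] $z\in\B(H)$ is exceptional for $S$, for the family\/ {\rm(II)}, and
for some $\kappa=O(H^{2\eta})$.  The square class is that of $\kappa$.
\end{itemize}
\end{prop}

\begin{proof}
\textit{Step 1: the lattice.}
Put $R:=\Z[\vartheta]$ and $\alpha:=a-b^2\vartheta$.  The norm of $\alpha$ is
$Y^2$, where $Y:=b^ny$ is a nonzero integer prime to $b$.  So $b$ is invertible
in $R/\alpha R$, whence $R/\alpha R\cong\Z/Y^2\Z$.  Consequently the ideal
$\Lambda:=YR+\alpha R$ has index $|Y|$ in $R$, and $\Lambda^2\subset\alpha R$.

For $\xi\in E_f$ let $\tp(\xi)=\sum_\theta\xi(\theta)/f'(\theta)$ be the
coefficient of $\vartheta^{n-1}$ in $\xi$.  The pairing $\tp(\xi\xi')$ is
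unimodular on $R$.  Hence
\[
\langle\xi,\xi'\rangle:=\tp(\xi\xi'/\alpha)
\]
is integral on $\Lambda$, with determinant $\pm Y^2/Y^2=\pm1$.  Multiplication
by $\vartheta$ is a self-adjoint operator $T$ on $\Lambda$ with characteristic
polynomial $f$.

The triple $(\Lambda,\langle\,,\rangle,T)$ has at most $2^n$ automorphisms,
since an automorphism acts by $\pm1$ on each eigenline.  Its isomorphism class
determines $f$ and the square class.  Indeed, an isomorphism onto the triple
built from $\alpha'$ is multiplication by some $\xi\in E_f^*$, and then
$\alpha'=\xi^2\alpha$.

\smallskip\noindent\textit{Step 2: successive minima.}
Give $\Lambda\otimes\R$ the Euclidean norm
\[
\|\xi\|^2:=\sum_\theta\frac{|\xi(\theta)|^2}{|\alpha(\theta)f'(\theta)|}.
\]
Then $|\langle\xi,\xi'\rangle|\le\|\xi\|\,\|\xi'\|$, and
$\|T\xi\|\le2H\|\xi\|$ because $|\theta|\le2H$.  The Gram matrices of the
pairing and of the norm have the form $J^{\mathsf t}J$ and
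$\overline J^{\mathsf t}J$, so $\Lambda$ has covolume $1$.  Let
$\lambda_1\le\dots\le\lambda_n$ be the successive minima, attained at
independent vectors $v_1,\dots,v_n$.  The integer matrix
$(\langle v_i,v_j\rangle)$ is nonsingular, so $\lambda_i\lambda_{\pi(i)}\ge1$
for some permutation $\pi$ and all $i$.  Hence $\lambda_i\lambda_{n+1-i}\ge1$.
Since $\prod\lambda_i\ll1$ by Minkowski's theorem, we obtain
$\lambda_i\lambda_{n+1-i}\asymp1$.

We claim that $\lambda_{i+1}\le2H\lambda_i$ for $i\le g$.  Otherwise the span of
$v_1,\dots,v_i$ is $T$-stable.  Over $\C$ it is then a sum of eigenlines, so the
pairing does not vanish on it, and $\lambda_i\ge1$.  This gives
$2H<\lambda_{i+1}\le\lambda_{g+1}\ll1$, which is false.

We can therefore write $\lambda_i\asymp H^{-\beta_i}$, where
\[
\beta_{n+1-i}=-\beta_i,\qquad d_i:=\beta_i-\beta_{i+1}\in[0,1],
\]
and each $H^{d_i}$ is a power of $2$.  There are $O((\log H)^g)$ possible vectors
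$\beta$, and $\beta_1=d_1+\dots+d_g$.  Choose a basis $e_1,\dots,e_n$ of
$\Lambda$ with $\|e_i\|\asymp\lambda_i$.  The symmetric integer matrices
$A:=(\langle e_i,e_j\rangle)$ and $B:=(\langle e_i,Te_j\rangle)$ determine the
triple, and
\begin{equation}
\label{entries}
A_{ij}\ll H^{-\beta_i-\beta_j},\qquad B_{ij}\ll H^{1-\beta_i-\beta_j}.
\end{equation}

\smallskip\noindent\textit{Step 3: the range $\eta\le\beta_1\le g-\eta$.}
We may add to each $e_j$ any combination $\sum_{i<j}m_{ij}e_i$ with integers
$0\le m_{ij}\le\lambda_j/\lambda_i$, and \eqref{entries} still holds.  So each
triple yields $\gg\prod_{i<j}H^{\beta_i-\beta_j}$ pairs $(A,B)$.  The number of
isomorphism classes of triples with a given $\beta$ is thus $O(H^{D'})$, where
\[
D':=\sum_{i\le j}(-\beta_i-\beta_j)_++\sum_{i\le j}(1-\beta_i-\beta_j)_+
 -\sum_{i<j}(\beta_i-\beta_j).
\]
Let $\sum'$ denote a sum over $i<j$ with $i+j\le n$.  By the symmetry of
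$\beta$, the three sums in $D'$ are respectively
\begin{gather*}
\sideset{}{'}\sum(\beta_i+\beta_j)+\sum_{i\le g}2\beta_i,\qquad
D+\sideset{}{'}\sum(\beta_i+\beta_j-1)_++\sum_{i\le g}(2\beta_i-1)_+,\\
2\sideset{}{'}\sum(\beta_i+\beta_j)+\sum_{i\le g}2\beta_i .
\end{gather*}
Hence $D'=D-(\omega_1+\dots+\omega_g)$, where
\[
\omega_i:=\sum_{j=i+1}^{n-i}\min(1,\beta_i+\beta_j)-(2\beta_i-1)_+ .
\]
Since $d_{i+1}+\dots+d_{n-i}=\beta_i+\beta_{i+1}$, we can rewrite this as
\[
\omega_i=\sum_{j=i}^{n-i}\min(1-d_j,\ \beta_i+\beta_{j+1}).
\]
Every term here is nonnegative.  Keeping only the terms with $i=1$ and $j\le g$
gives
\[
D-D'\ge\sum_{j=1}^g\min(1-d_j,\beta_1)\ge\min(g-\beta_1,\beta_1)\ge\eta .
\]
So this range produces at most $H^{D-\eta+o(1)}$ pairs consisting of a
polynomial and a square class.  These form the set in the proposition.

\smallskip\noindent\textit{Step 4: the range $\beta_1<\eta$.}
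By \eqref{entries}, the entries of $A$ are $O(H^{2\eta})$ and those of $B$ are
$O(H^{1+2\eta})$.  Use the family (I) attached to $A$, with $z=B$; then
$f_z=f$.  Suppose $\Delta(z)\ne0$.  Let $w\in\Z^n$ be the coordinate vector of
$\alpha\in\Lambda$, and write $w=\sum u_\theta\Gamma_\theta$.  The pairing of the
$\theta$-component of $\alpha$ with itself is $\alpha(\theta)/f'(\theta)$.  By
Lemma~\ref{eigen} it also equals $u_\theta^2/f'(\theta)$.  Thus
$u_\theta^2=a-b^2\theta$, and (a) holds.

\smallskip\noindent\textit{Step 5: the range $\beta_1>g-\eta$.}
Here the integer $\langle e_1,T^ke_1\rangle=\tp(\vartheta^ke_1^2/\alpha)$ is
$O(H^{k-2g+2\eta})$.  It vanishes for $0\le k\le n-2$, and for $k=n-1$ it is an
integer $\kappa=O(H^{2\eta})$.  These are also the values of
$\tp(\vartheta^k\kappa)$, so $e_1^2=\kappa\alpha$.  We have $\kappa\ne0$ because
$E_f$ is reduced.  By Lagrange interpolation, the coefficient vector of
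$e_1\in\Z[\vartheta]$ is $\sum\pm e_1(\theta)\Gamma_\theta$ in the family (II).
So (b) holds.
\end{proof}


\section{An auxiliary linear form}
\label{sec auxiliary}

From now until the end of the proof of Proposition~\ref{mainprop}, we fix a
family, $\kappa$ and $S$.  Put $N:=H^{\eps}$, where $\eps>0$ is sufficiently
small in terms of $g$.  In expressions of the form $N^{O(1)}$, $H^{O(1)}$ and
$e^{O(\eps h)}$ in this section, the constants do not depend on $\eps$, and $H$
is large in terms of $\eps$.  We take $\eta_1$ so small in terms of $\eps$ that
$\kappa$, $r$ and all coefficients of the polynomials $f_z$, $\rho_z$,
$\gamma_z$, $\Delta$ in $z$ and $X$ have absolute value at most $N^{1/2}$.

When $\Delta(z)\ne0$, let $q(z)$ be the largest $S$-number dividing $\Delta(z)$.
We call $z\in\B(H)$ \emph{good} if $|\Delta(z)|\ge H^{\wt\Delta}/N$ and
$q(z)\le N$.

\begin{lemma}
\label{good}
There exists $c>0$, depending only on $g$, such that all but
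$H^{D+o(1)}N^{-c}$ elements of $\B(H)$ are good.
\end{lemma}

\begin{proof}
Lemma~\ref{sublevel}(a) handles the first condition.  If $q(z)>N$, then
$\Delta(z)$ is divisible by an $S$-number $q$ with $N<q\le Nr\le H$.  There are
$H^{o(1)}$ such $q$, and $\cont(\Delta)/q\le N^{-1/2}$.  Now apply
Lemma~\ref{sublevel}(b).
\end{proof}

We next sort the solutions by size.  For $x=a/b^2$ put
\[
\ell:=\log\max(|a|,b^2H),\qquad
\ell_\infty:=\log\max(1,|x|/H),\qquad
\ell_p:=\log|x|_p\quad(p\in S).
\]
For a solution these numbers are nonnegative, and
$\sum_{v\in\Sbar}\ell_v=\ell-\log H$.

\begin{defi}
\label{type}
The \emph{type} of a solution $(z,x)$ with $z$ good is the tuple
$(q,h,(l_v)_{v\in\Sbar})$ defined as follows.  We set $q:=q(z)$.  We let $h$ be
the least number $(1+\eps)^j\log H$, with $j\ge0$ an integer, which is at least
$\ell$.  Finally $l_v$ is the largest integer multiple of $\eps h/s$ which is at
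most $\ell_v$.
\end{defi}

Thus $h\ge\log H$ and $(1-\eps)h\le\ell\le h$, and
\begin{equation}
\label{suml}
(1-2\eps)h-\log H\le\sum_{v\in\Sbar}l_v\le h-\log H .
\end{equation}
Fix a type.  For $p\in S$, let $p^{k_p}$ be the least power of $p$ which exceeds
$H^{l_p/(4h)}$, so that $k_p\ge1$.  Put
\[
M:=4q^2\prod_{p\in S}p^{k_p}\le4N^2rH^{1/4}\le H^{1/3}.
\]
Let $k$ be $1$ or $m$, and embed $\Z^k$ in $\Z^m$ as the last $k$ coordinates.
A \emph{$k$-cell} for our type is a set
\[
\{z_0+Mt:\ t\in\Z^k,\ |t|\le N\},
\]
where $z_0$ is good and $q(z_0)=q$.

If $\Delta(z)\ne0$, then each root $\theta$ of $f_z$ extends uniquely to a power
series $\theta(\zeta)$ which is a root of $f_{z+\zeta}$, and $\Gamma_\theta$
extends to a vector of power series $\Gamma_\theta(\zeta)$.  We need an explicit
form of Eisenstein's theorem for these series.

\begin{lemma}
\label{eisenstein}
Let $z\in\Z^m$ satisfy $\Delta:=\Delta(z)\ne0$.  As power series in
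$\zeta/(4\Delta^2)$, both $\theta(\zeta)$ and $\Delta\Gamma_\theta(\zeta)$ have
algebraic integer coefficients.
\end{lemma}

\begin{proof}
The algebraic integer $f_z'(\theta)\rho_z(\theta)$ divides $\Delta$.  Substitute
$\zeta=\Delta^2\zeta'$ and $\theta(\zeta)=\theta+\Delta y$ in
$f_{z+\zeta}(\theta(\zeta))=0$, and divide by $\Delta f_z'(\theta)$.  The result
has the form $y=G(\zeta',y)$, where $G$ has algebraic integer coefficients and
lies in the ideal $(\zeta',y^2)$.  So $y$ is an integral series in $\zeta'$
without constant term.  It follows that
\[
f'_{z+\zeta}(\theta(\zeta))/f_z'(\theta)\quad\text{and}\quad
\rho_{z+\zeta}(\theta(\zeta))/\rho_z(\theta)
\]
are integral series in $\zeta'$ with constant term $1$.  We conclude using
$(1+4Y)^{-1/2}\in\Z[[Y]]$.
\end{proof}

To a solution $(z,x)$ we attach the vector of power series in $k$ variables
\[
W(\tau):=\sum_\theta u_\theta\,\Gamma_\theta(M\tau),
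\]
which deforms $w=W(0)$ while keeping its eigencoordinates fixed.  An
automorphism of $\Qbar$ permutes the series $\Gamma_\theta(\zeta)$ up to sign.
Since it fixes $w$, it permutes the $u_\theta$ in the same way and with the same
signs.  So $W$ has rational coefficients.  As the $u_\theta$ are algebraic
integers, Lemma~\ref{eisenstein} gives
\begin{equation}
\label{denoms}
\Delta(z)\,W(\tau)\in\Z\bigl[\bigl[\tau/(4\Delta(z)^2)\bigr]\bigr]^n .
\end{equation}

Now fix a $k$-cell with centre $z_0$.  Write $\theta_j(t)$ and
$\Gamma_j(t)=(\Gamma_{ij}(t))_i$, for $1\le j\le n$, for the series
$\theta(Mt)$ and $\Gamma_\theta(Mt)$ attached to the roots of $f_{z_0}$.

\begin{lemma}
\label{radius}
\begin{itemize}
\item[(a)] For $p\in S$, the coefficients of $t^I$ in $\theta_j(t)$ and in
$q\Gamma_{ij}(t)$ have $p$-adic absolute value at most $p^{-k_p|I|}$.
\item[(b)] The series $\theta_j$ and $\Gamma_{ij}$ are holomorphic on the complex
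polydisc $|t|\le H^{1/2}$, where they satisfy $|\theta_j|\le N^{O(1)}H$ and
$|\Gamma_{ij}|\le N^{O(1)}H^{-\sigma_i}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{eisenstein}, since $|\Delta(z_0)|_p=|q|_p$.

For (b), divide $z_i$ by $H^{\wt z_i}$ and $X$ by $H$.  Then $z_0$ lies in the
unit polydisc, so the roots $\theta$ and the numbers $f'_{z_0}(\theta)$ and
$\rho_{z_0}(\theta)$ are at most $N^{O(1)}$ in absolute value.  The product of
the last $2n$ numbers is at least $1/N$ in absolute value, so each is at least
$N^{-O(1)}$.  By Rouch\'e's theorem there is a constant $C$, depending only on
$g$, with the following property.  On the polydisc of radius $N^{-C}$ about
$z_0$, the roots are holomorphic, and $f_z'(\theta)$ and $\rho_z(\theta)$ differ
from their central values by at most half of the absolute values of the latter.
So the rescaled $\Gamma_\theta$ is holomorphic and bounded by $N^{O(1)}$ there.
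Since $MH^{1/2}\le H^{5/6}<HN^{-C}$, undoing the scaling gives (b).
\end{proof}

The following proposition is the heart of the paper.

\begin{prop}
\label{auxiliary}
There are constants $K,c_0>0$, depending only on $g$, for which the following
holds.  The solutions $(z,x)$ of a given type with $z$ in a given $k$-cell can
be divided into at most $2^{ns}$ classes, and to each class one can attach a
nonzero $\Phi\in\Z[t_1,\dots,t_k]^n$, in such a way that
\begin{itemize}
\item[(a)] $\Phi$ has degree at most $Kh/\log H$, and its coefficients have
absolute value at most $e^{nh}$;
\item[(b)] for every solution $(z_0+Mt',x)$ in the class, the series
$\Phi(t'+\tau)\cdot W(\tau)$ has no terms of degree at most $c_0h/\log H$.  In
particular $\Phi(t')\cdot w=0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\|\cdot\|_\infty$ be the supremum norm on the complex polydisc $|t|\le2N$.
For $p\in S$, let $\|\cdot\|_p$ be the largest $p$-adic absolute value of a
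coefficient.  On series converging on the closed unit polydisc, this norm is
invariant under integer translations of $t$.

\smallskip\noindent\textit{Step 1: the classes.}
Let $(z_0+Mt',x)$ be a solution, and let $v\in\Sbar$.  By Lemma~\ref{radius} we
may evaluate $\theta_j$ and $\Gamma_j$ at $t'$ in $\C_v$.  This gives the roots
$\theta$ and the vectors $\Gamma_\theta$ at $z_0+Mt'$, up to order and sign.
Hence there are $u_{v,j}\in\C_v$ with $u_{v,j}^2=\kappa(a-b^2\theta_j(t'))$ such
that the Taylor series at $t'$ of
\[
W_v(t):=\sum_ju_{v,j}\Gamma_j(t)
\]
is $W(\tau)$.  Since $W$ has rational coefficients, the expansion of $W_v$ at
$t=0$ has coefficients in $\Q_v$.

Put $\mu_v:=\sqrt{\kappa a}$, except that $\mu_\infty:=\sqrt{\kappa b^2H}$ when
$|x|\le H$.  Then $|\mu_p|_p=|\kappa|_p^{1/2}\le1$ and
$|\mu_\infty|=e^{h/2+O(\eps h)}$.  We claim that there are signs
$\chi_{v,j}\in\{1,-1\}$ with
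\begin{equation}
\label{close}
\Bigl|\frac{u_{\infty,j}}{\mu_\infty}-\chi_{\infty,j}\Bigr|
 \le e^{-l_\infty+O(\eps h)},\qquad
\Bigl|\frac{u_{p,j}}{\mu_p}-\chi_{p,j}\Bigr|_p\le|2|_p^{-1}e^{-l_p}.
\end{equation}
If $v=\infty$ and $|x|\le H$, then $l_\infty=0$, and the claim follows from
Lemma~\ref{radius}(b).  In all other cases $\xi:=u_{v,j}/\mu_v$ satisfies
$(\xi-1)(\xi+1)=-\theta_j(t')/x$.  One of the two factors has absolute value at
least $|2|_v$, and Lemma~\ref{radius} gives the required bound for the other.

We put two solutions in the same class when they have the same signs
$\chi_{v,j}$.  Fix a nonempty class, and a reference solution in it, whose data
we mark with a star.

\smallskip\noindent\textit{Step 2: the box principle.}
Choose $K$ with $(1+5/K)^D\le5/4$, and put
\[
d:=\lceil Kh/\log H\rceil,\qquad d':=d+\lceil4h/\log H\rceil,\qquad
Q:=e^{5h/12}H^{-g}.
\]
Let $L$ and $L'$ be the numbers of monomials in $k$ variables of degree less
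than $d$ and less than $d'$.  Then $L'/L\le(d'/d)^k\le5/4$.  Note that both $L'$
and $(2^{k+1}N)^{d'}$ are $e^{O(\eps h)}$.

Consider the vectors $\Phi\in\Z[t]^n$ of degree less than $d$ whose $i$th entry
has all coefficients in $[0,QH^{\sigma_i}]$.  By \eqref{basic} and $n\ge3$, their
number exceeds
\[
(Q^nH^{gn})^L=e^{5nhL/12}\ge e^{hL'} .
\]
Let $\Phi$ be one of these vectors or a difference of two of them.  By
Lemma~\ref{radius} and Cauchy's inequalities, the coefficient of $t^I$ in
$\Phi\cdot W_v^*$ is an element of $\Q_v$ of absolute value at most
\begin{equation}
\label{coeffs}
V H^{-(|I|-d)_+/2}\quad(v=\infty),\qquad\quad
|q|_p^{-1}p^{-k_p(|I|-d)_+}\quad(v=p),
\end{equation}
for a number $V=Qe^{h/2+O(\eps h)}$ independent of $\Phi$.

Cut $[-V,V]$ into $\lceil e^{l_\infty}\rceil$ equal intervals.  Cut $q^{-1}\Z_p$
into at most $pe^{l_p}$ discs of radius at most $|q|_p^{-1}e^{-l_p}$.  By
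\eqref{suml}, for each $I$ there are at most $2re^h/H\le e^h$ ways to choose one
piece at every $v\in\Sbar$.  So two of our vectors give the same pieces for all
$I$ with $|I|<d'$.  Let $\Phi\ne0$ be their difference.  It satisfies (a), and we
claim that
\begin{equation}
\label{refsmall}
\|\Phi\cdot W_\infty^*\|_\infty\le Qe^{h/2-l_\infty+O(\eps h)},\qquad
\|\Phi\cdot W_p^*\|_p\le|q|_p^{-1}e^{-l_p}.
\end{equation}
The terms of degree less than $d'$ obey these bounds by construction.  For the
other terms we use \eqref{coeffs}.  At $p$ we have $p^{-k_p(d'-d)}\le e^{-l_p}$
by the choice of $k_p$.  At $\infty$ there are at most $2^{kj}$ monomials of
degree $j$, and $2^{k+1}N\le H^{1/4}$.  So the terms of degree at least $d'$
contribute at most
\[
V\sum_{j\ge d'}(2^{k+1}N)^jH^{-(j-d)/2}
\le2V(2^{k+1}N)^dH^{-(d'-d)/4}\le Ve^{-h+O(\eps h)}.
\]
Since $l_\infty\le h$, this proves \eqref{refsmall}.

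\smallskip\noindent\textit{Step 3: the other solutions.}
For any solution in the class we have
\[
\Phi\cdot W_v=\frac{\mu_v}{\mu_v^*}\,\Phi\cdot W_v^*
 +\mu_v\sum_j\Bigl(\frac{u_{v,j}}{\mu_v}-\frac{u_{v,j}^*}{\mu_v^*}\Bigr)
 \,\Phi\cdot\Gamma_j .
\]
Lemma~\ref{radius} gives $\|\Phi\cdot\Gamma_j\|_\infty\le Qe^{O(\eps h)}$ and
$\|\Phi\cdot\Gamma_j\|_p\le|q|_p^{-1}$.  Together with \eqref{close} and
\eqref{refsmall}, this yields
\[
\|\Phi\cdot W_\infty\|_\infty\le Qe^{h/2-l_\infty+O(\eps h)},\qquad
\|\Phi\cdot W_p\|_p\le|2q|_p^{-1}e^{-l_p}.
\]
Write $\Phi(t'+\tau)\cdot W(\tau)=\sum_IG_I\tau^I$ with $G_I\in\Q$.  Then
$|G_I|_v\le\|\Phi\cdot W_v\|_v$ for each $v\in\Sbar$.  By \eqref{suml},
\[
\prod_{v\in\Sbar}|G_I|_v\le QHe^{-h/2+O(\eps h)}
 =H^{1-g}e^{-h/12+O(\eps h)}\le e^{-h/13},
\]
as $\eps$ is small.  On the other hand $G_0=\Phi(t')\cdot w$ is an integer, and
$|\Delta(z_0+Mt')|\le H^{O(1)}$.  So \eqref{denoms} gives
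$\prod_{p\notin S}|G_I|_p\le H^{C|I|}$ for all $I$, with $C$ depending only on
$g$.  By the product formula, $G_I=0$ whenever $|I|\le h/(14C\log H)$.
\end{proof}

In the next two sections we fix one class and work over $\C$.  We put
$\psi_j:=\Phi\cdot\Gamma_j$, and we write $u_j$ for $u_{\infty,j}$.  The functions
$\psi_j$ are not all zero, because $\Phi\ne0$ and the matrix $(\Gamma_{ij})$ is
invertible.  For each solution in the class, Proposition~\ref{auxiliary} says
that
\begin{equation}
\label{vanish}
u_1\psi_1+\dots+u_n\psi_n\ \text{ vanishes at $t'$ to order greater than }
c_0h/\log H .
\end{equation}


\section{Solutions of large height}
\label{sec large}

In this section $k=1$.  We will show that \eqref{vanish} can hold at only
boundedly many points $t'$.  First we must make sure that the function in
\eqref{vanish} is not identically zero.

Let $\mathcal G$ be the group of signed $n\times n$ permutation matrices.  Suppose
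$\pi_1,\dots,\pi_n\in\mathcal G$ are such that $\pi_i$ sends the first standard
basis vector to plus or minus the $i$th.  Then the form
$\Psi(u):=\det(\pi_1u,\dots,\pi_nu)$ is nonzero, since
$\Psi(1,0,\dots,0)=\pm1$.  The product of $\Psi(\pi u)$, over all such $\Psi$ and
all $\pi\in\mathcal G$, is $\mathcal G$-invariant.  It therefore equals
$\Psi_0(u_1^2,\dots,u_n^2)$ for a nonzero symmetric form $\Psi_0$ with integer
coefficients.  With $\theta$ running through the roots of $f_z$, put
\[
\Theta(z,X):=\Psi_0\bigl((X-\theta)_\theta\bigr)\in\Z[z,X].
\]
Since $z\mapsto f_z$ is dominant, $\Theta(z,0)$ is a nonzero polynomial of bounded
degree.

\begin{prop}
\label{large}
There is a constant $C_0$, depending only on $g$, such that if $k=1$ and
$h\ge C_0\log H$, then the solutions in any one class involve only $O(1)$
parameters $z$ with $\Theta(z,0)\ne0$.
\end{prop}

\begin{proof}
Let $\mathcal K$ be the field generated over $\C(t)$ by the functions
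$\theta_j(t)$ and $\sqrt{\rho_{z_0}(\theta_j(t))}$.  It is Galois over $\C(t)$, of
degree at most $2^nn!$.  Its Galois group permutes the $\psi_j$ up to sign, in the
same way as it permutes the $\theta_j$.  By \eqref{basic} we have
$f_{z_0+Mt}=f_{z_0}\pm Mt\rho_{z_0}$.  This polynomial is irreducible over
$\C(t)$, since $\Delta(z_0)\ne0$ implies that $f_{z_0}$ and $\rho_{z_0}$ are
coprime.  So the action on the indices $j$ is transitive.

Let $(z,x)$ be a solution in the class with $\Theta(z,0)\ne0$, and suppose that
$\sum u_j\psi_j$ is identically zero.  For each $i$, apply an automorphism which
sends $\theta_1$ to $\theta_i$.  We obtain $n$ linear relations
$(\pi_iu)\cdot\psi=0$, with $\pi_i$ as above.  As $\psi\ne0$, it follows that
$\Psi(u)=0$ for one of our forms $\Psi$.  Since
$u_j^2=\kappa b^2(x-\theta_j(t'))$, this gives $\Theta(z,x)=0$.  But $\Theta(z,X)$
is a nonzero polynomial in $X$ with integer coefficients of size $H^{O(1)}$.
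Hence $|a|$ and $b^2$ are at most $H^{O(1)}$, and $h\ll\log H$.  This is
impossible if $C_0$ is large enough.

Let $\Omega\in\mathcal K^*$ be the Wronskian, with respect to $t$, of a basis of
the $\C$-span of $\psi_1,\dots,\psi_n$.  Up to a constant factor it is independent
of the basis, and the nonzero function $\sum u_j\psi_j$ belongs to some basis.  By
\eqref{vanish}, and after enlarging $C_0$, the order of $\Omega$ at $t'$ is
therefore at least
\[
c_0h/\log H-n\ge c_0h/(2\log H).
\]

Now count the poles of $\Omega$ on the smooth projective curve with function
field $\mathcal K$.  Each of $t$, $\theta_j$ and $\sqrt{\rho_{z_0}(\theta_j)}$ has
$O(1)$ poles, counted with multiplicity, since it satisfies a monic equation over
$\C[t]$ of bounded total degree.  The $\Gamma_{ij}$ and their first $n$
derivatives are rational expressions of bounded degree in these functions, so
they also have $O(1)$ poles.  The Wronskian is a polynomial of degree at most $n$
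in the $\Gamma_{ij}$ and those derivatives, whose coefficients are polynomials in
$t$ of degree at most $nKh/\log H$.  Thus $\Omega$ has $O(h/\log H)$ poles, and
equally many zeros.  Our holomorphic branches identify the disc $|t|<2N$ with an
open subset of the curve.  So there are only $O(1)$ possible points $t'$.
\end{proof}


\section{Solutions of moderate height}
\label{sec moderate}

When $h\ll\log H$, the order of vanishing in \eqref{vanish} may be too small for
the Wronskian to be of use.  In compensation, $\Phi$ has bounded degree.  Here we
let all the parameters vary.

\begin{prop}
\label{moderate}
If $k=m$ and $h\le C_0\log H$, then the solutions in any one class involve at
most $H^{o(1)}N^{m-1/2}$ parameters $z$.
\end{prop}

\begin{proof}
Write $z=z_0+Mt$, and form the product over all choices of signs
\[
F(t,X):=\prod_{\pm}\Bigl(\sum_{j=1}^n\pm\Delta(z)\,\psi_j(t)
 \sqrt{X-\theta_j(t)}\Bigr).
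\]
It is nonzero, since the square roots are linearly independent and $\psi\ne0$.
It is a symmetric polynomial, with integer coefficients, in the $n$ quantities
\[
\Delta(z)^2\psi_j^2\,(X-\theta_j)
=(\Phi\cdot\gamma_z(\theta_j))^2\,\rho_z(\theta_j)\,(X-\theta_j)
 \prod_{i\ne j}\bigl(f_z'(\theta_i)\rho_z(\theta_i)\bigr)^2 .
\]
So $F\in\Z[t,X]$.  By Proposition~\ref{auxiliary}(a), $F$ has bounded degree and
coefficients of size $H^{O(1)}$.  The same is then true of its irreducible factors
in $\Z[t,X]$.  By \eqref{vanish}, each solution in the class satisfies
$F_1(t',x)=0$ for some irreducible factor $F_1$.  Moreover $|a|$ and $b$ are at
most $H^{C_0}$.  We count the possible $t'$ for each factor separately.

If $\deg_XF_1=0$, then there are $O(N^{m-1})$ of them.

If $\deg_XF_1\ge2$, fix the $S$-number $b$, which can be done in $H^{o(1)}$ ways.
Then apply Corollary~\ref{hilbert} to $F_1(t,Y/b^2)$, with denominators cleared.
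This gives $H^{o(1)}N^{m-1/2}$ values of $t'$.

Finally let $F_1=p_1(t)X-p_0(t)$ with $p_1\ne0$.  We discard the $O(N^{m-1})$
zeros of $p_1$, and put
\[
G(t):=p_1^{\,n+1}f_{z_0+Mt}(p_0/p_1)\in\Z[t].
\]
Since $n+1$ is even and $f_z(x)$ is a square for every solution, $G(t')$ is the
square of an integer of size $H^{O(1)}$.  By Lemma~\ref{nosection}, $G$ is not a
square in $\C(t)$.  So $Y^2-G(t)$ is irreducible, and Corollary~\ref{hilbert}
again gives $H^{o(1)}N^{m-1/2}$ values of $t'$.
\end{proof}


\section{Proof of Theorem~\ref{mainthm}}
\label{sec proof}

We first combine the last two sections.  The number $\eps$ is now fixed in terms
of $g$.

\begin{proof}[Proof of Proposition~\ref{mainprop}]
We begin by checking that only $H^{o(1)}$ types occur.  There are $H^{o(1)}$
choices for the $S$-number $q\le N$.  A solution $(z,x)$ with $z\in\B(H)$ gives an
$S$-integral point on $y^2=f_z(x)$, and $f_z$ is separable with coefficients of
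size $H^{O(1)}$.  So Theorem~\ref{baker} gives $h\le H^{O(1)}$, which leaves
$O(\log H)$ values of $h$.  The numbers $sl_v/(\eps h)$ are $s$ nonnegative
integers with sum at most $s/\eps$.  There are at most $2^{s+s/\eps}=H^{o(1)}$ such
tuples.

Fix a type.  Take $k=1$ if $h\ge C_0\log H$, and $k=m$ otherwise.  Since
$MN\le H$, the range of the coordinate $z_i$ in $\B(H)$ is a union of
$O(H^{\wt z_i}/N)$ progressions with difference $M$ and at most $N$ terms.  Using
these for the last $k$ coordinates, we divide $\B(H)$ into $O(H^D/N^k)$ pieces.
A piece which contains the parameter of a solution of our type lies in the
$k$-cell centred at that parameter.  Each cell carries at most $2^{ns}=H^{o(1)}$
classes.  By Propositions~\ref{large} and~\ref{moderate}, the solutions of our
type involve at most $H^{D+o(1)}N^{-1/2}$ parameters with $\Theta(z,0)\ne0$.

Now sum over the types.  Add the $O(H^{D-1})$ zeros of $\Theta(z,0)$ in $\B(H)$,
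and the parameters which are not good; the latter include the zeros of $\Delta$.
By Lemma~\ref{good}, the number of exceptional elements of $\B(H)$ is at most
\[
H^{D+o(1)}\bigl(N^{-1/2}+N^{-c}+H^{-1}\bigr).
\]
This is $O(H^{D-\eta_1})$ provided we also require $\eta_1<\eps\min(c,1/2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
If $y=0$, then $x$ is an integer with $|x|\le2H$, and $c_n$ is determined by $x$
and the other coefficients.  So such points contribute $O(H^{D-n+1})$ pairs.

Put $\eta:=\eta_1/(10D)$ and $\delta:=\eta/3$.  There are at most $H^{\delta}$ sets
$S$ with $r\le H^{\delta}$.  Fix one of them, and consider the pairs $(f,P)$ with
$y\ne0$ for which $S$ is the set of primes dividing the denominator of $x$.  We
count the possibilities for $f$ and the square class of $P$ by means of
Proposition~\ref{reduction}.

The set excluded there has $H^{D-\eta+o(1)}$ elements.  In case (a) there are
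$O(H^{2\eta D})$ matrices $A$.  For each of them we apply
Proposition~\ref{mainprop} with $H$ replaced by a constant multiple of
$H^{1+2\eta}$, which gives
\[
O\bigl(H^{2\eta D+(1+2\eta)(D-\eta_1)}\bigr)=O(H^{D-\eta})
\]
possibilities in total.  In case (b) there are $O(H^{2\eta})$ values of $\kappa$,
and Proposition~\ref{mainprop} gives $O(H^{D+2\eta-\eta_1})=O(H^{D-\eta})$
possibilities.

By Corollary~\ref{perclass}, each possibility accounts for $H^{o(1)}$ points $P$.
Summing over $S$, we obtain $H^{D-\eta+\delta+o(1)}=O(H^{D-\delta})$ pairs.
\end{proof}


\section{Further questions}
\label{sec questions}

\subsection{The size of the saving}

Our value of $\delta$ is very small.  On the other hand, choosing integers
$x\ll H$ and $y\ll H^{n/2}$ together with $c_1,\dots,c_{n-1}$, and solving for
$c_n$, produces $\gg H^{D-g+1/2}$ pairs $(f,P)$ with $P$ integral.  It is natural
to ask whether these small points give the true order of magnitude.

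\begin{question}
For $g\ge2$, is the average number of integral points on $C_f$, for $f\in\F(H)$,
equal to $H^{1/2-g+o(1)}$?
\end{question}

\subsection{Rational points}

Proposition~\ref{reduction} applies to all rational points with $y\ne0$.  The
bound on $\rad(P)$ is needed in two essential places.  First, the solutions
compared in Proposition~\ref{auxiliary} must be close to infinity at the same
places, and those places must be few and small enough that $M$ is less than $H$.
Second, Theorem~\ref{baker} is what limits the number of values of $h$.  Points
with unrestricted denominators need not be close to one another at any place.
The prediction of \cite{BG,PS} for such points therefore lies beyond the argument
given here.


\end{document}
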